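# The number of closed ideals of operators on the classical Banach spaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the algebra of operators on an infinite-dimensional separable classical Banach space has exactly $3$, $4$ or $2^{\mathfrak c}$ closed ideals, and we determine which case occurs. The new cases include $\ell_1\oplus c_0$, every separable $C(K)$ not isomorphic to $c_0$, and the spaces $(\bigoplus_n\ell_q^n)_{\ell_p}$ and $(\bigoplus_n\ell_q^n)_{c_0}$. In particular, a problem of Laustsen, Odell, Schlumprecht and Zsák has a negative answer. We also show that $\mathscr B(\ell_\infty)$ has at least $2^{\mathfrak c}$ closed ideals, and exactly $2^{2^{\mathfrak c}}$ under the Continuum Hypothesis.

## 1. Introduction

Let $\mathscr B(X)$ be the algebra of bounded operators on a Banach space $X$. Ideals are two-sided, and we count $\{0\}$ and $\mathscr B(X)$. Call $X$ **rich** if the power set of $\mathbb R$ order-embeds into the lattice of closed ideals of $\mathscr B(X)$. If $X$ is rich and separable, there are exactly $2^{\mathfrak c}$ closed ideals.

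Laustsen and Smith [LS] added the Baernstein and Schreier spaces to a growing list of rich spaces. The question behind that list goes back to Calkin, Gohberg–Markus–Feldman and Pietsch: which classical spaces have few closed ideals, and how many do the others have? We answer it for the separable ones.

For $1\le p,q\le\infty$ put
$$Z_{p,q}=\Big(\bigoplus_{n}\ell_q^n\Big)_{\ell_p},$$
where $p=\infty$ means the $c_0$-sum.

### Previously known results

- There are exactly three closed ideals for $\ell_p$ ($p<\infty$) and $c_0$ [GMF]. There are exactly four for $Z_{\infty,2}$ [LLR] and $Z_{1,2}$ [LSZ].
- $L_p[0,1]$ is rich for $1<p\ne2<\infty$ (Johnson and Schechtman [JS]). So are $\ell_p\oplus\ell_q$ for $1\le p<q<\infty$ and $\ell_p\oplus c_0$ for $1<p<\infty$ (Freeman, Schlumprecht and Zsák [FSZ2]).
- For $\ell_1\oplus c_0$ there are uncountably many closed ideals (Sirotkin and Wallis [SW]; see also the survey remark in [AL]).
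- For $L_1=L_1[0,1]$, $C[0,1]$ and $\ell_\infty$ there are at least $\mathfrak c$ (Johnson, Pisier and Schechtman [JPS]). Answering a question in [JPS], Nasseri [N] found a fourth proper *large* ideal in $\mathscr B(L_1)$, meaning one not contained in the strictly singular operators. He also reports that Acuaviva has announced $2^{\mathfrak c}$ closed ideals in $\mathscr B(L_1)$, with details deferred.
- For $C(K)$ with $K$ countable, the ideals we know from the literature come from factorization through $C(L)$-spaces and from the Szlenk index [B]. They are at most countable in number.
- For $Z_{\infty,1}$, Laustsen, Odell, Schlumprecht and Zsák [LOSZ] proved that the maximal ideal is unique. They posed a factorization problem whose positive solution would give exactly four closed ideals. Partial results for $Z_{p,1}$ and $Z_{p,\infty}$ are in [W].

### Results

Let $\mathcal C$ be the smallest class of Banach spaces that contains the scalar field and all $Z_{p,q}$, and is closed under isomorphism, finite direct sums, and the operations

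- $X\mapsto L_p(\mu;X)$, where $1\le p<\infty$ and $L_p(\mu)$ is separable;
- $X\mapsto C(K;X)$, where $K$ is compact metric.

**Theorem A.** *For every infinite-dimensional $X\in\mathcal C$, exactly one of the following holds.*

1. *$X$ is isomorphic to $c_0$ or some $\ell_p$, and $\mathscr B(X)$ has three closed ideals.*
2. *$X$ is isomorphic to $Z_{\infty,2}$ or $Z_{1,2}$, and $\mathscr B(X)$ has four closed ideals.*
3. *$X$ is rich, and $\mathscr B(X)$ has exactly $2^{\mathfrak c}$ closed ideals.*

Thus the converse of the Gohberg–Markus–Feldman theorem holds in $\mathcal C$, and $\mathcal C$ contains no example of the kind sought in [FSZ2, Problem 14]. Theorem A follows from the known results above and the next theorem.

**Theorem B.** *The following spaces are rich.*

- *(a) $\ell_1\oplus c_0$.*
- *(b) $C[0,\omega^\omega]$.*
- *(c) $Z_{p,q}$ for all $1\le p,q\le\infty$ with $q\notin\{2,p\}$.*
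- *(d) $L_1$, with all the ideals between the representable and the Dunford–Pettis operators.*
- *(e) $L_1$, and $C(K)$ for every non-scattered compact Hausdorff $K$, with all the ideals inside the weakly compact operators. This includes $C[0,1]$ and $\ell_\infty$.*

In view of Acuaviva's announcement, we claim no priority for the bare count for $L_1$. We have not seen his proof. Parts (d) and (e) give $2^{\mathfrak c}$ large and $2^{\mathfrak c}$ small ideals in $\mathscr B(L_1)$. As far as we know, all the other cases of Theorem B are new. The case $Z_{\infty,1}$ answers the problem of [LOSZ] negatively.

Our last result shows that for $\ell_\infty$ the lower bound $2^{\mathfrak c}$ need not be the true count.

**Theorem C.** *Assume the Continuum Hypothesis. Then $\mathscr B(\ell_\infty)$ has exactly $2^{2^{\mathfrak c}}$ closed ideals.*

**Conventions.** We use real scalars. The lower bounds pass to complex scalars through $J\mapsto J+iJ$. The letter $C$ denotes constants depending only on the exponents, $p'$ is the conjugate exponent, and $\varepsilon_1,\varepsilon_2,\dots$ are independent random signs.

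## 2. A criterion

The following is a form of the method of [JS] and [FSZ2].

**Lemma 1.** *Let $E$ and $F$ be isomorphic to complemented subspaces of $X$. Suppose there are operators $T_A\in\mathscr B(E,F)$, for $A\subseteq\mathbb N$, and a bounded sequence $(\psi_n)$ in $\mathscr B(E,F)^*$ such that*

- *(i) $\psi_n(T_A)\ge1/2$ for $n\in A$;*
- *(ii) $\psi_n(UT_AV)\to0$ as $n\to\infty$ outside $A$, for all contractions $U\in\mathscr B(F)$ and $V\in\mathscr B(E)$.*

*Then $X$ is rich.*

*Proof.* Regard $T_A$ as an operator on $X$. For a free ultrafilter $\mathcal U$, the set
$$J_{\mathcal U}=\{S\in\mathscr B(X):\lim_{\mathcal U}\psi_n(USV)=0\ \text{ for all }U\in\mathscr B(X,F),\ V\in\mathscr B(E,X)\}$$
is a closed ideal, and
$$T_A\in J_{\mathcal U}\iff A\notin\mathcal U.\tag{1}$$
Fix an almost disjoint family $\mathcal A$ of $\mathfrak c$ infinite subsets of $\mathbb N$. For $\mathcal S\subseteq\mathcal A$, let $I(\mathcal S)$ be the closed ideal generated by $\{T_A:A\in\mathcal S\}$. If $A\in\mathcal A\setminus\mathcal S$, choose a free $\mathcal U\ni A$. Then $I(\mathcal S)\subseteq J_{\mathcal U}$ but $T_A\notin J_{\mathcal U}$. So $I$ is an order embedding. ∎

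The second half of the proof needs only closed ideals satisfying (1).

Richness passes to the dual of a reflexive space, by taking adjoints. It also passes from a complemented subspace $Y$ to $X$, through the map
$$J\mapsto\{S\in\mathscr B(X):USV\in J\text{ for all }U\in\mathscr B(X,Y),\ V\in\mathscr B(Y,X)\}.$$

When $E=\bigoplus E_m$, $F=\bigoplus F_m$ and $T_m\colon E_m\to F_m$ are given, $T_A$ denotes the diagonal operator with entries $T_m$ for $m\in A$ and $0$ otherwise. A functional on $\mathscr B(E_n,F_n)$ acts on $S\in\mathscr B(E,F)$ through the diagonal block $S_{nn}$.

## 3. The space $\ell_1\oplus c_0$

Expanders of large girth factor well through Hilbert space locally, but not globally. A similar contrast is used in communication complexity [HHH].

By [LPS], for arbitrarily large $d$ there are $d$-regular graphs of arbitrarily large girth whose adjacency matrix has norm at most $2\sqrt d$ on the vectors with sum zero. Choose such graphs $G_n$, with degree $d_n$ and $N_n$ vertices, so that
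$$d_n\ge n^2d_{n-1},\qquad \operatorname{girth}(G_n)>2N_{n-1},\qquad N_n\ge2d_n,$$
where $d_0=4$ and $N_0=1$.

Let $\Gamma$ be the disjoint union of the vertex sets. Let $T_A\colon\ell_1(\Gamma)\to c_0(\Gamma)$ be given by the adjacency matrix of $\bigcup_{m\in A}G_m$. Writing $S(x,y)=(Se_y)(x)$, put
$$\psi_n(S)=\frac1{N_n}\sum_{x,y\in G_n}\Big(\frac{1_{x\sim y}}{d_n}-\frac1{N_n}\Big)S(x,y).$$
Then $\|\psi_n\|\le2$, and $\psi_n(T_A)=1-d_n/N_n\ge1/2$ for $n\in A$. The matrix in parentheses has norm at most $2/\sqrt{d_n}$. Hence, if $S(x,y)=\langle u_x,v_y\rangle$ on $G_n\times G_n$ for vectors in a Hilbert space, then
$$|\psi_n(S)|\le 2d_n^{-1/2}\max_x\|u_x\|\max_y\|v_y\|.\tag{2}$$

Let $n\notin A$ and let $U,V$ be contractions. The number $\psi_n(UT_AV)$ is separately affine in the $2N_n$ vectors $U^*e_x$ and $Ve_y$, which lie in the unit ball of $\ell_1(\Gamma)$. To bound it, we may therefore assume that these are signed unit vectors. They are supported on a set $W$ with $|W|\le2N_n$.

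We factor the matrix of $T_A$ on $W\times W$, using an orthonormal system $(e_s,e'_s)_{s\in\Gamma}$.

- If $m\in A$ and $m>n$, then $W\cap G_m$ induces a forest. Root its components and let $s^-$ be the parent of $s$. Put $u_s=e_s+e'_{s^-}$ and $v_t=e_{t^-}+e'_t$, omitting undefined terms.
- If $m\in A$ and $m<n$, put $u_s=d_m^{1/4}e_s$ and $v_t=d_m^{-1/4}\sum_{s\sim t}e_s$.
- If $m\notin A$, use zero vectors.

Then $T_A(s,t)=\langle u_s,v_t\rangle$ on $W\times W$, and all the vectors have norm at most $d_{n-1}^{1/4}$. By (2), $|\psi_n(UT_AV)|\le2/n$. Lemma 1 gives Theorem B(a). ∎

## 4. The space $C[0,\omega^\omega]$

Let $K_L=\{t\subseteq\mathbb N:|t|\le L\}$, a compact subset of $\{0,1\}^{\mathbb N}$ whose $L$th derived set is $\{\emptyset\}$. Put $k_m=2^{3^m}$ and $L_m=k_m^2$, and let
$$E_m=\ell_\infty^{k_m}(C(K_{k_m})),\qquad F_m=C(K_{L_m}).$$
By the Mazurkiewicz–Sierpiński theorem, the $c_0$-sums $E$ and $F$ of these spaces are hyperplanes of $C[0,\omega^\omega]$, hence isomorphic to it. Write $F=C_0(\Omega)$ with $\Omega=\bigsqcup_m K_{L_m}$, so that $F^*=\ell_1(\Omega)$.

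**The operators.** Write $k=k_n$ and $L=L_n$. Cut $t\in K_L$, in increasing order, into consecutive blocks $t^1,\dots,t^k$ of length $k$. The last blocks may be short or empty. Each map $t\mapsto t^i$ is continuous. Define a contraction $T_n\colon E_n\to F_n$ by
$$T_n(f_1,\dots,f_k)(t)=\frac1k\sum_{i=1}^kf_i(t^i).$$

**The functionals.** All limits in $a$ or $a_j$ are taken along one fixed free ultrafilter. For $t=\{a_1<\dots<a_L\}$, put $t_j=\{a_1,\dots,a_j\}$, and write $\operatorname{Lim}=\lim_{a_1}\cdots\lim_{a_L}$.

Let $j=(i-1)k+l$ with $1\le i,l\le k$. Define $g_{t_j}\in E_n$ as follows. Its $i$th coordinate is the indicator of the clopen set of all $s\in K_k$ that begin with the first $l$ elements of $t^i$. Its other coordinates are zero. This vector depends only on $t_j$. Put
$$\psi_n(S)=\frac1k\sum_{j=1}^{L}\operatorname{Lim}\,(Sg_{t_j})(t).$$
For fixed $l$, the sum of the $g_{t_j}$ over $i$ has norm one. Hence $\|\psi_n\|\le1$. Also $\psi_n(T_n)=1$.

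By continuity of $Sg_{t_j}$, we may replace the point $t$ by $t_j$ in the $j$th term. Moreover $g_{t_j}\to0$ weakly as $a_j\to\infty$, so $\operatorname{Lim}(Sg_{t_j})(t_{j-1})=0$. Therefore
$$|\psi_n(S)|\le\frac1k\sum_{j=1}^L\operatorname{Lim}\|S^*(\delta_{t_j}-\delta_{t_{j-1}})\|.\tag{3}$$

**A potential function.** Fix $n\notin A$ with $n\ge2$, and put $\eta=4/k_{n+1}$. For $s\in K_{L_m}$ define
$$h(s)=1+2|s|\quad(m<n),\qquad h(s)=1+2|s|/L_m\quad(m\ge n).$$
Thus $h\le H:=1+2L_{n-1}$.

For $b\in\mathbb N$ and $s\in K_{L_m}$, let $r_bs=s\cap[1,b]\in K_{L_m}$ if $m\le b$, and $r_bs=\infty$ otherwise. Here $\delta_\infty=0$ and $h(\infty)=0$. The operator $R_bf=f\circ r_b$ on $F$ has finite rank, and $R_b^*y\to y$ in norm for every $y\in\ell_1(\Omega)$. Also $h\circ r_b\in F$. We claim that
$$\|T_A^*(\delta_s-\delta_{r_bs})\|\le h(s)-h(r_bs)+\eta.\tag{4}$$

If $m>b$, the left side is at most $1\le h(s)$. Suppose $m\le b$.

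- If $m<n$, then either $r_bs=s$ or $h$ drops by at least $2$.
- If $m=n$, the left side is zero.
- If $m>n$, at most $(|s|-|r_bs|)/k_m+2$ blocks change, and each contributes at most $2/k_m$.

This proves (4).

Now let $U,V$ be contractions. Put $y_t=U^*\delta_t$ for $t\in K_L$; this is weak* continuous in $t$. Put $\nu_t=|y_t|$ when $|t|=L$, and recursively $\nu_u=w^*\text{-}\lim_a\nu_{u\cup\{a\}}$ when $|u|<L$. Then $|y_u|\le\nu_u$ and $\|\nu_u\|\le1$ for every $u$.

Since $R_b^*y_{u\cup\{a\}}\to R_b^*y_u$ in norm, (4) gives
$$\lim_a\|T_A^*(y_{u\cup\{a\}}-y_u)\|\le\lim_a\int h\,d\nu_{u\cup\{a\}}-\int h\circ r_b\,d\nu_u+\eta+\|R_b^*y_u-y_u\|.$$
Let $b\to\infty$, and set $\Phi_j=\operatorname{Lim}\int h\,d\nu_{t_j}\in[0,H]$. We obtain
$$\operatorname{Lim}\|T_A^*(y_{t_j}-y_{t_{j-1}})\|\le\Phi_j-\Phi_{j-1}+\eta.$$
Summing over $j$ and using (3),
$$|\psi_n(UT_AV)|\le\frac{1+2k_{n-1}^2}{k_n}+\frac{4k_n}{k_{n+1}}\longrightarrow0.$$
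Lemma 1 gives Theorem B(b). ∎

## 5. The spaces $Z_{p,q}$ for $1<p<\infty$

These spaces are reflexive, so by duality we may assume $1\le q<p<\infty$ and $q\ne2$.

For operators between finite-dimensional spaces, let $\gamma_p$ be the norm of factorization through $\ell_p$. The numbers $c_N=\gamma_p(\mathrm{id}_{\ell_q^N})$ increase to infinity. Otherwise an ultraproduct argument would give one of two contradictions. For $q=1$, it would embed $\ell_1$ in a reflexive $L_p$-space. For $q>1$, it would embed $\ell_q$ complementably in an $L_p$-space, contrary to the Kadec–Pełczyński theorem.

Given $N$ and $0<\delta<1$, let $\xi_1,\dots,\xi_N$ be independent $\{0,1\}$-valued variables of mean $\delta$ on a finite probability space. Define
$$T\colon\ell_q^N\to L_p(\ell_q^N),\quad Tx=\delta^{-1/p}(\xi_jx_j)_j,$$
$$Q\colon L_p(\ell_q^N)\to\ell_q^N,\quad Qf=(\mathbb E\,\xi_jf_j)_j.$$
Rosenthal's inequality [R1] says that independent $X_j\ge0$ satisfy
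$$\Big\|\sum X_j\Big\|_r\le C_r\Big(\big(\sum\mathbb EX_j^r\big)^{1/r}+\sum\mathbb EX_j\Big)\qquad(r\ge1).$$
With $r=p/q$ and $X_j=\xi_j|x_j|^q$ this gives
$$\|Tx\|\le C(\|x\|_p+w\|x\|_q),\qquad w=\delta^{1/q-1/p}.\tag{5}$$

Put $\psi(S)=\delta^{-1/p'}N^{-1}\operatorname{tr}(QS)$. Then $\psi(T)=1$, and $\|\psi\|\le1$ because $|\mathbb E\xi_jf_j|\le\delta^{1/p'}\|f\|$. Averaging the conjugates of $QS$ by signed permutations gives $N^{-1}\operatorname{tr}(QS)\,\mathrm{id}$. Since $\|Q\|\le1$, it follows that
$$|\psi(S)|\le\kappa\,\gamma_p(S),\qquad\kappa=(\delta c_N)^{-1}.\tag{6}$$

We choose such blocks $T_m\colon E_m\to F_m$ recursively, starting from $N_0=1$. Define $\eta_m$ by $\eta_m^{1-q/p}=2^{-m}$, and let $\Gamma_m=\gamma_p(\bigoplus_{i<m}T_i)$, using $\ell_p$-sums. First choose $\delta_m$, and then $N_m\ge N_{m-1}$, so that
$$w_m(N_{m-1}/\eta_m)^q\le2^{-m},\qquad\kappa_m(\Gamma_m+1)\le2^{-m}.$$
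The $\ell_p$-sums $E$ and $F$ of the $E_m$ and $F_m$ embed complementably in $Z_{p,q}$.

Let $n\notin A$, let $U,V$ be contractions, and let $V_m\colon E_n\to E_m$ be the blocks of $V$. For $m>n$, let $P_m$ be the coordinate projection onto
$$J_m=\{j:\|V_m^*e_j^*\|>\eta_m\}.$$
Since $\|V_m^*e_j^*\|\le\sum_{i\le N_n}|(V_me_i)_j|$, we have $|J_m|\le(N_n/\eta_m)^q$. By (5), $T_m$ has norm at most $2C$ on $\ell_p(J_m)$. Because $\|\cdot\|_p\le\|\cdot\|_q$, the operator $x\mapsto(T_mP_mV_mx)_{m\in A,\,m>n}$ factors through $\ell_p$ with constant $2C$.

For $\|x\|\le1$ we also have $\|(I-P_m)V_mx\|_p\le\eta_m^{1-q/p}$. So (5) gives $\|T_m(I-P_m)V_m\|\le2C\,2^{-m}$. By (6),
$$|\psi_n(UT_AV)|\le\kappa_n(\Gamma_n+2C)+2C\,2^{-n}\longrightarrow0.$$
Lemma 1 gives Theorem B(c) for $1<p<\infty$. ∎

## 6. The $c_0$-sums and $\ell_1$-sums

Fix $1\le q<\infty$ with $q\ne2$. We treat $Z_{\infty,q}$ and its dual $Z_{1,q'}$ together.

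Call a finite-dimensional space *admissible* if it is isometric to some $\ell_q^N$ or, when $q>1$, to some $\ell_2^N$. By Khintchine's inequality, every $c_0$-sum of admissible spaces embeds complementably in $Z_{\infty,q}$.

**Lemma 2.** *Let $F_n$ be admissible and let $E_n$ be a finite $\ell_\infty$-sum of admissible spaces. Let $T_n\in\mathscr B(E_n,F_n)$ and $\psi_n\in\mathscr B(E_n,F_n)^*$ be uniformly bounded, with $\psi_n(T_n)=1$. Suppose there are Rademacher sums $G_n=\sum_j\varepsilon_jb_{n,j}$ in $E_n$ with $|\psi_n(S)|\le\mathbb E\|SG_n\|$ for all $S$. Put*
$$\theta(m,n)=\sup\{\mathbb E\|T_mVG_n\|:V\in\mathscr B(E_n,E_m),\ \|V\|\le1\}.$$
*Assume that*
$$\lim_n\theta(m,n)=0\ \text{ for each }m,\qquad\lim_n\limsup_m\theta(m,n)=0.\tag{7}$$
*Then $Z_{\infty,q}$ and $Z_{1,q'}$ are rich.*

*Proof.* By (7) we may pass to a subsequence for which $\theta_n:=\sup_{m\ne n}\theta(m,n)\to0$.

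Let $I$ be a finite set with $n\notin I$, and let $U\colon(\bigoplus_{m\in I}F_m)_\infty\to F_n$ be a contraction. Define a seminorm on $\mathbb R^I$ by
$$\mathcal N(a)=\sup\{\|Uy\|:\|y_m\|\le|a_m|\text{ for all }m\}.$$
The spaces $F_n$ have cotype $\rho=\max(2,q)$ uniformly. Hence, for any finite family $(a^i)$,
$$\Big(\sum_i\mathcal N(a^i)^\rho\Big)^{1/\rho}\le C\Big\|\sum_i|a^i|\Big\|_\infty .$$
Maurey's theorem [DJT, Theorem 10.9] says that a $(\rho,1)$-summing operator on a $C(K)$-space is $s$-summing for $s>\rho$, with a constant depending only on $\rho$ and $s$. Take $s=\rho+1$. Pietsch's domination theorem gives a probability vector $\lambda$ with
$$\|Uy\|\le C\Big(\sum_m\lambda_m\|y_m\|^s\Big)^{1/s}.$$
Thus, by Kahane's inequality, every contraction $V=(V_m)\colon E_n\to(\bigoplus_{m\in I}E_m)_\infty$ satisfies
$$|\psi_n(UT_IV)|\le C\Big(\sum_m\lambda_m\mathbb E\|T_mV_mG_n\|^s\Big)^{1/s}\le C\theta_n.\tag{8}$$

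Since $E_n$ is finite-dimensional, the $n$th diagonal block of $UT_AV$ is the limit of the blocks obtained from the finite sets $A\cap[1,L]$. So (8) verifies Lemma 1 for the $c_0$-sums.

For the $\ell_1$-sums, use $T_A^*$ and the functionals $S\mapsto\psi_n((S_{nn})^*)$. Truncate $A$ in the same way and take adjoints. Then (8) applies again. ∎

### The case $q=1$

The construction is a random analogue of the Kakeya maximal operator over a finite field (cf. [EOT]).

Let $k=n^2$, $M=n^3$ and $E_n=\ell_\infty^k(\ell_1^k)$, so that $\|f\|=\max_i\sum_j|f(i,j)|$. Let $F_n=L_1^M$, with normalized counting measure. For $x\in\{1,\dots,k\}^k$ put
$$\varphi_f(x)=\sum_{i=1}^kf(i,x_i).$$
With $x$ uniformly distributed, $|f|_H=(\mathbb E\varphi_f^2)^{1/2}$ is a Hilbertian seminorm. If $\|f\|\le1$, then $|\mathbb E\varphi_f|\le1$ and $\operatorname{Var}\varphi_f\le1$. So $|f|_H\le\sqrt2\|f\|$.

Choose independent uniform points $x^1,\dots,x^M$, and define $T_nf=(\varphi_f(x^a))_{a\le M}$. Symmetrization and the contraction principle [LT, Theorem 4.12] give
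$$\mathbb E\sup_{\|f\|\le1}\big(\|T_nf\|-\mathbb E|\varphi_f|\big)\le\frac4M\sum_{i}\mathbb E\max_j|Y_{ij}|,\qquad Y_{ij}=\sum_a\varepsilon_a1_{\{x^a_i=j\}}.$$
The number $B$ of nonzero terms in $Y_{ij}$ is binomial with mean $n$. Hence $\mathbb EY_{ij}^6\le15\,\mathbb EB^3\le75n^3$, and $\mathbb E\max_j|Y_{ij}|\le3n^{5/6}$. We can therefore fix the points so that
$$\|T_nf\|\le|f|_H+12n^{-1/6}\|f\|\qquad(f\in E_n).\tag{9}$$

Let $b_a=\sum_ie_{i,x_i^a}$, a unit vector of $E_n$. Put
$$\psi_n(S)=\frac1{kM}\sum_{a=1}^M(Sb_a)(a),\qquad G_n=\frac1k\sum_{a=1}^M\varepsilon_ab_a.$$
Since $(T_nb_a)(a)=k$, we have $\psi_n(T_n)=1$. Also $\psi_n(S)=\mathbb E\,M^{-1}\sum_a\varepsilon_a(SG_n)(a)$, so $|\psi_n(S)|\le\mathbb E\|SG_n\|$.

It remains to bound $\|\psi_n\|$, for which we use a second representation. Let $f=\sum_i\varepsilon_ie_{i,j_i}$, where the $j_i$ are uniform and all choices are independent. Then $\|f\|=1$. Let $h(a)=\operatorname{sign}(T_nf)(a)$, with $\operatorname{sign}0=0$.

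For fixed $i$ and $a$, write $(T_nf)(a)=\varepsilon_i1_{\{j_i=x_i^a\}}+W$. The variable $W$ is independent of $(\varepsilon_i,j_i)$, and its law does not depend on $i$ or $a$. Computing each coordinate gives $\mathbb E[h(a)f]=(c/k)\,b_a$, where
$$c=\tfrac12\mathbb E[\operatorname{sign}(W+1)-\operatorname{sign}(W-1)]\ge\mathbb P(W=0)\ge(1-1/k)^{k-1}\ge1/e.$$
Therefore $c\,\psi_n(S)=\mathbb E\,M^{-1}\sum_ah(a)(Sf)(a)$, and $\|\psi_n\|\le e$.

Finally, $\sqrt M/k=n^{-1/2}$ and $\|G_n\|\le n$. Applying (9) to $T_m$ gives
$$\theta(m,n)\le\sqrt2\,n^{-1/2}+12\,m^{-1/6}n.$$
The space $F_m$ is $m^{3/2}$-isomorphic to a Hilbert space, so also $\theta(m,n)\le Cm^{3/2}n^{-1/2}$. These two bounds give (7).

### The case $q>1$

We use operators of the type introduced in [SZ]. Let $r=\max(q,q')>2$, $n\ge3$ and $\delta=1/\log n$. On a finite probability space, let $\xi_1,\dots,\xi_n$ be independent, symmetric and $\{0,\pm1\}$-valued, with $\mathbb P(\xi_j\ne0)=\delta$. Define
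$$R_n\colon\ell_2^n\to L_r,\quad e_j\mapsto\delta^{-1/r}\xi_j,\qquad\qquad Y_n\colon\ell_2^n\to L_{r'},\quad e_j\mapsto\delta^{-1/r'}\xi_j.$$
Then $Y_n^*R_n=I$, $\|Y_ne_j\|=1$ and $\|Y_n\|\le\log n$. Rosenthal's inequality for mean-zero variables [R1] gives
$$\|R_nx\|\le C(\|x\|_r+w_n\|x\|_2),\qquad w_n=\delta^{1/2-1/r}\to0.$$

Let $\varepsilon=(\varepsilon_1,\dots,\varepsilon_n)$ and let $B\colon\ell_2^n\to\ell_2^m$ be a contraction. Its rows have norm at most $1$, and $\|B\|_{HS}^2\le\min(m,n)$. Khintchine's inequality gives $\mathbb E\|B\varepsilon\|_r\le Cn^{1/r}$. Hence
$$\mathbb E\|R_mB\varepsilon\|\le\beta(m,n):=C\min\big(\sqrt m,\ n^{1/r}+w_m\sqrt n\big).$$

If $q>2$, take
$$T_n=R_n,\qquad\psi_n(S)=n^{-1}\operatorname{tr}(Y_n^*S),\qquad G_n=n^{-1/2}(\log n)\,\varepsilon.$$
If $q<2$, take
$$T_n=R_n^*,\qquad\psi_n(S)=n^{-1}\operatorname{tr}(SY_n),\qquad G_n=n^{-1/2}Y_n\varepsilon.$$
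In both cases $\|\psi_n\|\le1$ and $\psi_n(T_n)=1$. The identity $\operatorname{tr}D=\mathbb E\langle D\varepsilon,\varepsilon\rangle$ gives $|\psi_n(S)|\le\mathbb E\|SG_n\|$. Moreover,
$$\theta(m,n)\le Cn^{-1/2}(\log n)\,\beta(m,n).\tag{10}$$
For $q>2$ this is immediate. For $q<2$, write $W=R_m^*VY_n=B|W|$ in polar form. Then
$$\mathbb E\|W\varepsilon\|\le\|W\|_{HS}=\|W^*B\|_{HS}\le C\,\mathbb E\|Y_n^*V^*R_mB\varepsilon\|\le C(\log n)\,\beta(m,n).$$
Since $r>2$, (10) implies (7). This completes the proof of Theorem B(c). ∎

## 7. Large ideals on $L_1$

Let $a_n=4^n$ and $G_n=\mathbb F_2^{a_n}\times\mathbb F_2^{a_n}\times\mathbb F_2$. We realize $L_1$ on the group $G=\prod_nG_n$, with Haar measure. The function
$$b_n(u,v,w)=(-1)^{u\cdot v+w}$$
on $G_n$ has mean zero. It has exactly $4^{a_n}$ nonzero Fourier coefficients, each equal to $\pm2^{-a_n}$.

Let $T_A$ be convolution with the product probability measure whose $n$th factor has density $1+b_n$ for $n\in A$, and density $1$ otherwise. It is a positive contraction. Its Fourier multiplier vanishes at infinity, so it is compact on $L_2$. By uniform integrability it is Dunford–Pettis on $L_1$.

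For $x\in G_n$, let $1_x$ be the indicator of $\{g\in G:g_n=x\}$. Put
$$\psi_n(S)=\sum_{x,y\in G_n}b_n(x+y)\langle S1_x,1_y\rangle.$$
Then
$$|\psi_n(S)|\le\sum_x\|S1_x\|_1\le\|S\|.\tag{11}$$
If $S$ is also bounded on $L_2$, then $\psi_n(S)=\operatorname{tr}(\Phi_nS)$, where $\Phi_n$ is convolution on $G$ with the function $b_n(g_n)$. On $L_2$, the operator $\Phi_n$ has norm $2^{-a_n}$ and trace norm $2^{a_n}$. By Parseval's identity, $\psi_n(T_A)=1$ for $n\in A$.

We verify condition (ii) of Lemma 1. Suppose first that $U$ and $V$ are bounded on $L_2$, and let $n\notin A$. On the characters of $\prod_{m<n}G_m$, the operator $T_A$ is a contraction of rank at most $2^{2a_n/3+n}$. On the span of all other characters it has $L_2$-norm at most $2^{-a_{n+1}}$. Hence
$$|\psi_n(UT_AV)|\le\|U\|_{2\to2}\|V\|_{2\to2}\big(2^{n-a_n/3}+2^{-3a_n}\big)\longrightarrow0.$$

Now let $U,V$ be arbitrary contractions on $L_1$. Every operator $V$ on $L_1$ has a modulus $|V|$, a positive operator of the same norm with $|Vf|\le|V||f|$. Put
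$$V_Kf=1_{\{|V|1\le K\}}\,Vf,$$
and define $U_K$ in the same way. These operators are bounded on $L_1$ and $L_\infty$, hence on $L_2$. By (11) and the positivity of $T_A$,
$$|\psi_n(UT_AV-U_KT_AV_K)|\le\int_{\{|V|1>K\}}|V|1+\int_{\{|U|1>K\}}|U|T_A|V|1.$$
The right side does not depend on $n$ and tends to $0$ as $K\to\infty$. This proves (ii).

The representable operators on $L_1$ are those that factor through $\ell_1$ (Lewis–Stegall). Such an operator has the form $Sf=\sum_i\langle f,g_i\rangle f_i$ with $\sum_i\|g_i\|_1\|f_i\|_1<\infty$. For a rank-one operator we have $|\psi_n(g\otimes f)|\le\|g\|_1\|f\|_1$, and also $|\psi_n(g\otimes f)|\le2^{-a_n}\|g\|_2\|f\|_2$ when $f\in L_2$. Approximation and dominated convergence give $\psi_n(S)\to0$.

Thus every $J_{\mathcal U}$ contains the ideal of representable operators. We may add that ideal to the generators of each $I(\mathcal S)$ in Lemma 1. This proves Theorem B(d). ∎

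## 8. Small ideals on $L_1$, $C(K)$ and $\ell_\infty$

As in [JPS], the operators factor as $\ell_1\to\ell_2\to L_1$. We use almost orthogonal systems, in the spirit of [FSZ1], and separate the ideals by metric entropy.

Let $d$ be a large power of $2$. We need two standard facts.

- By Hoeffding's inequality for random sign vectors, $\ell_2^d$ contains $\lfloor e^{\sqrt d/8}\rfloor$ unit vectors whose pairwise inner products have modulus at most $d^{-1/4}$.
- A uniform probability space with $d^4$ points carries $d$ symmetric signs, any four of which are independent. Take $(-1)^{\operatorname{Tr}P(t)}$ for $t\in\mathbb F_d$, where $P$ is a random polynomial of degree at most three. Their linear combinations satisfy $\|f\|_4^4\le3\|f\|_2^4$, so $\|f\|_1\ge\|f\|_2/\sqrt3$.

Choose such numbers $d_n\ge16$, with corresponding sets of vectors $W_n$, and put $M_n=d_n^4$. Let $d_n$ grow so fast that
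$$\sum_{m<n}|W_m|\le M_n,\qquad d_{n+1}^{-1/4}\le M_n^{-3}.$$
Put $H=(\bigoplus\ell_2^{d_n})_{\ell_2}$ and $W=\bigcup W_n$. Define $R_A\colon\ell_1(W)\to H$ by $R_Ae_x=x$ for $x\in\bigcup_{n\in A}W_n$, and $R_Ae_x=0$ otherwise.

Given an atomless probability $\mu$, choose independent partitions of its measure space, the $n$th having $M_n$ atoms of equal measure. Sending the basis of $\ell_2^{d_n}$ to the signs on the $n$th partition defines a contraction $J\colon H\to L_1(\mu)$.

For $S\colon X\to Y$ and $\epsilon>0$, define
$$h_n(S,\epsilon)=\sup_U\log N(US(B_X),\epsilon).$$
Here $N$ is the covering number by $\epsilon$-balls, and $U$ ranges over contractions from $Y$ into spaces of dimension at most $M_n$. Let $\mathcal E_{\mathcal U}$ consist of all $S$ with
$$\lim_{\mathcal U}\frac{h_n(S,\epsilon)}{(\log M_n)^2}=0\qquad\text{for every }\epsilon>0.$$
This is a closed operator ideal. Indeed, composition with contractions does not increase $h_n$. Also $h_n(S+S',2\epsilon)\le h_n(S,\epsilon)+h_n(S',\epsilon)$, and $h_n(S',\epsilon)=0$ when $\|S'\|\le\epsilon$.

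**Lemma 3.** *$JR_A\in\mathcal E_{\mathcal U}$ if and only if $A\notin\mathcal U$.*

*Proof.* If $n\in A$, let $U$ be the conditional expectation onto the $n$th partition. The set $J(W_n)$ is $3^{-1/2}$-separated. So $h_n(JR_A,1/4)\ge\log|W_n|$, which grows faster than $(\log M_n)^2$.

Now let $n\notin A$ with $M=M_n\ge2/\epsilon^2$. Let $U\colon H\to Z$ be a contraction with $\dim Z\le M$. By Auerbach's lemma there are at most $M$ norm-one functionals $z_i^*$ with $\|z\|\le\sum_i|z_i^*(z)|$.

Fix $i$, and suppose that $s$ vectors $x\in\bigcup_{m>n}W_m$ satisfy $|z_i^*(Ux)|>\epsilon/M$. Adding them with suitable signs gives
$$(s\epsilon/M)^2\le s+s^2M^{-3}.$$
Hence $s\le2M^2/\epsilon^2\le M^3$. So the set $I$ of all $x\in W\setminus W_n$ with $\|Ux\|>\epsilon$ has at most $M+M^4$ elements.

The image of the unit ball under $UR_A$ lies within $\epsilon$ of $U(\operatorname{absconv}I)$. By Maurey's empirical method, each point of $\operatorname{absconv}I$ is within $l^{-1/2}$ of an average of $l$ points of $\pm I\cup\{0\}$: sample $l$ independent such points with the given mean. Taking $l=\lceil\epsilon^{-2}\rceil$ gives
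$$h_n(JR_A,2\epsilon)\le h_n(R_A,2\epsilon)\le l\log(5M_n^4).\qquad∎$$

For $L_1$, put $T_A=JR_AP$, where $P\colon L_1\to\ell_1(W)$ has a right inverse. By Lemma 3, the ideals $\mathcal E_{\mathcal U}\cap\mathscr B(L_1)$ satisfy (1).

If $K$ is not scattered, it carries an atomless Radon probability $\mu$. Let $\iota\colon c_0(W)\to C(K)$ be an isometric embedding. Since $R_A^*$ maps $H$ into $c_0(W)$, we can define
$$T_A=\iota R_A^*J^*|_{C(K)}\in\mathscr B(C(K)).$$
Then $T_A^*=jJR_A\iota^*$, where $j\colon L_1(\mu)\to C(K)^*$ is the inclusion. The map $j$ has a left inverse, by the Lebesgue decomposition. The quotient map $\iota^*$ onto $\ell_1(W)$ has a right inverse. So the closed ideals $\{S:S^*\in\mathcal E_{\mathcal U}\}$ satisfy (1).

In both cases $T_A$ factors through $H$, so it is weakly compact. This proves Theorem B(e). ∎

## 9. Proof of Theorem A

Call the spaces in cases 1 and 2 *exceptional*. Their ideal counts are those of [GMF, LLR, LSZ]. An exceptional space $X$ has a *base* $D$, equal to $\ell_p$ or $c_0$. It satisfies $X\cong X\oplus D\cong X\oplus X$, and it is isomorphic to the $D$-sum of countably many copies of itself. We show that every member of $\mathcal C$ is finite-dimensional, exceptional or rich.

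**The basic spaces.** The space $Z_{p,p}$ is $\ell_p$ or $c_0$. For $1<p<\infty$ we have $Z_{p,2}\cong\ell_p$, by Pełczyński's theorem. The spaces $Z_{1,2}$ and $Z_{\infty,2}$ are exceptional, and Theorem B(c) covers all other $Z_{p,q}$.

An infinite-dimensional separable $L_p(\mu)$ is isomorphic to $\ell_p$ if $p=2$ or $\mu$ is purely atomic. Otherwise it contains $L_p[0,1]$ complementably, and is rich by [JS] or Theorem B(d).

For infinite compact metric $K$, either $C(K)\cong c_0$ or $C(K)$ contains $C[0,\omega^\omega]$ complementably (see [R2]). In the second case it is rich by Theorem B(b).

**Direct sums.** A sum with a rich summand is rich. Adding a finite-dimensional space does not change an exceptional space. A sum of two exceptional spaces with the same base is exceptional. If their bases $D$ and $D'$ differ, the sum contains $D\oplus D'$ complementably. It is then rich by [FSZ2] or Theorem B(a).

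**Vector-valued spaces.** Let $Y$ be $L_p(\mu)$ or $C(K)$, and let $Y(X)$ be the corresponding $X$-valued space, with $X,Y\neq0$. It contains both $X$ and $Y$ complementably, so it is rich if either is. If one of them is finite-dimensional, $Y(X)$ is a finite power of the other.

Suppose finally that both are exceptional. Since $X\cong X\oplus X$, the space $Y(X)$ contains $Y\oplus X$ complementably. So it is rich if the bases differ. If both bases equal $D$, then $Y(X)$ is isomorphic to a Hilbert space or to the $D$-sum of copies of $X$. It is therefore exceptional. ∎

## 10. Proof of Theorem C

Since $|\mathscr B(\ell_\infty)|=2^{\mathfrak c}$, only the lower bound needs proof. We identify bounded finitely additive measures on $\mathbb N$ with Radon measures on $\beta\mathbb N$.

Let $\mu$ be a finitely additive probability on all subsets of $\mathbb N$ that vanishes on finite sets. By analogy with ultrafilters, call $\mu$ **selective** if every decreasing sequence of sets $(D_k)$ has a *diagonal set* $D$, meaning that
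$$\mu(D)=\lim_k\mu(D_k),\qquad\text{and}\qquad l\in D_k\text{ whenever }k<l\text{ both lie in }D.$$
Note that $D\setminus D_k$ is then finite for every $k$. Let $r_n(k)=\pm1$ according to the $n$th binary digit of $k$.

**Lemma 4 (CH).** *There is a family $\mathcal M$ of $2^{\mathfrak c}$ selective measures such that:*

- *the $r_n$ are independent symmetric signs for each $\mu\in\mathcal M$;*
- *$\sigma_*\mu'\perp\mu$ whenever $\mu\ne\mu'$ belong to $\mathcal M$ and $\sigma$ is an injection from a subset of $\mathbb N$ into $\mathbb N$.*

*Proof.* We imitate the usual construction of selective ultrafilters, beginning with one extension step.

Let $\mu$ be a probability on a countable algebra $\mathcal B$ that contains all finite sets and a decreasing sequence $(D_k)$. Assume $\mu$ vanishes on finite sets. Write $\mathcal B$ as an increasing union of finite algebras $\mathcal B_n$.

Run through $n=1,2,\dots$ and through the atoms $A$ of $\mathcal B_n$ with $\mu(A)>0$, always choosing points larger than those already chosen. Put $d_A=\lim_k\mu(A\cap D_k)$.

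- If $d_A>0$, choose $x_{n,A}\in A\cap D_k$, where $k$ is the last point chosen (initially $k=1$). Give it weight $d_A$.
- Choose $y_{n,A}\in A$ and give it weight $\mu(A)-d_A$.

This produces disjointly supported probabilities $\pi_n$ that agree with $\mu$ on $\mathcal B_n$. The set $D$ of all the $x_{n,A}$ satisfies $\pi_n(D)=\lim_k\mu(D_k)$. Taking ultrafilter limits of $\pi_n$ along even $n$ and along odd $n$ gives two extensions of $\mu$, and $D$ is a diagonal set for both. They give measures $1$ and $0$ to $\bigcup_n\operatorname{supp}\pi_{2n}$. Adjoin this set and $D$ to $\mathcal B$.

By CH, list all decreasing sequences of subsets of $\mathbb N$ in order type $\omega_1$. Start from asymptotic density on the algebra generated by the finite sets and the $r_n$. Build a binary tree of height $\omega_1$. At stage $\xi$, extend the measure arbitrarily to the algebra generated by adjoining the $\xi$th sequence, and then apply the extension step. Take unions at limit stages. Every set is eventually adjoined, so the branches give $2^{\mathfrak c}$ pairwise singular selective measures.

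Join two of these measures $\mu,\mu'$ if $\sigma_*\mu'\not\perp\mu$ for some partial injection $\sigma$. This relation is symmetric, because $\sigma$ induces a homeomorphism between clopen subsets of $\beta\mathbb N$. For fixed $\mu'$ and $\sigma$, pairwise singularity allows only countably many such $\mu$. Thus each vertex has at most $\mathfrak c$ neighbours, and a maximal independent set $\mathcal M$ has cardinality $2^{\mathfrak c}$. ∎

For $\mu\in\mathcal M$ define
$$T_\mu f=\Big(\int fr_n\,d\mu\Big)_n\qquad(f\in\ell_\infty).$$
This is a weakly compact operator on $\ell_\infty$, since it factors through $L_2(\mu)$.

Let $P_B$ be multiplication by $1_B$, and let $\mathscr K$ be the ideal of compact operators. Let $J_\mu$ consist of all $S\in\mathscr B(\ell_\infty)$ with the following property: for every $V\in\mathscr B(\ell_\infty)$ and $\epsilon>0$, there is $B\subseteq\mathbb N$ with
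$$\mu(B)>1-\epsilon\quad\text{and}\quad\operatorname{dist}(SVP_B,\mathscr K)<\epsilon.$$
This is a closed ideal; for sums, intersect the sets $B$.

If $\mu(B)>3/4$, the functionals $1_Br_n\mu=(T_\mu P_B)^*\delta_n$ are $1/2$-separated. So $\operatorname{dist}(T_\mu P_B,\mathscr K)\ge1/4$, and $T_\mu\notin J_\mu$.

**Lemma 5.** *If $\mu\ne\mu'$ belong to $\mathcal M$, then $T_\mu\in J_{\mu'}$.*

*Proof.* Fix a contraction $V$ and $0<\epsilon<1/4$. Put $\nu_k=V^*\delta_k$ and
$$\nu(A)=\sum_k2^{-k}|\nu_k|(A)+\int|\nu_k|(A)\,d\mu(k)\qquad(A\subseteq\mathbb N).$$
On $\beta\mathbb N$, write $\nu_k=g_k\nu$.

*Step 1: a Kadec–Pełczyński splitting on a set of large measure.* Let $s_j(k)=|\nu_k|\{|g_k|>j\}$. Choose $j_0$ such that $\int(s_{j_0}-s_j)\,d\mu\le\epsilon^2$ for all $j\ge j_0$. The sets $\{k:s_{j_0}(k)-s_j(k)\le\epsilon\}$ decrease in $j$ and have measure at least $1-\epsilon$.

Selectivity gives a set $Q$ with $\mu(Q)\ge1-\epsilon$, and integers $j(k)\ge j_0$ tending to infinity along $Q$, such that $s_{j_0}(k)-s_{j(k)}(k)\le\epsilon$ for $k\in Q$.

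Let $u_k$ be the restriction of $\nu_k$ to $\{|g_k|\le j_0\}$. The set $\{|g_k|>j(k)\}$ has $\nu$-measure at most $1/j(k)$. Approximating it by a clopen set, we find $A_k\subseteq\mathbb N$ for $k\in Q$ with
$$|u_k|\le j_0\nu,\qquad|\nu_k-u_k|(\mathbb N\setminus A_k)\le2\epsilon,\qquad\nu(A_k)\to0.$$

*Step 2: making the sets disjoint.* Intersect $Q$ with a diagonal set for the cofinite sets $\mathbb N\setminus\{l\in Q:\nu(A_l)>2^{-k}\}$, and remove finitely many points. This does not change $\mu(Q)$, and we may now assume $\sum_{k\in Q}\nu(A_k)\le\epsilon^2$.

By the definition of $\nu$ and Markov's inequality, the decreasing sets
$$\Big\{l:|\nu_l|\Big(\bigcup_{i\in Q,\ i\le k}A_i\Big)\le\epsilon\Big\}$$
have $\mu$-measure at least $1-\epsilon$. Intersect $Q$ with a diagonal set for them. Now $\mu(Q)\ge1-2\epsilon$, and the disjoint sets $A'_l=A_l\setminus\bigcup_{k\in Q,\,k<l}A_k$ satisfy
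$$|\nu_l-u_l|(\mathbb N\setminus A'_l)\le3\epsilon\qquad(l\in Q).\tag{12}$$

*Step 3: avoiding the disjoint sets.* Put
$$D_k=\bigcup\{A'_l:l\in Q,\ A'_l\cap[1,k]=\emptyset\},$$
and let $D$ be a diagonal set for $(D_k)$ with respect to $\mu'$. Then $D$ meets each $A'_l$ in at most one point. Sending that point to $l$ defines a partial injection $\sigma$.

Choose $k$ with $\mu'(D_k\setminus D)\le\epsilon$. Remove from $Q$ the finitely many $l$ for which $A'_l$ meets $[1,k]$. By Lemma 4 there is a set $Z$ with $\mu(Z)\ge1-\epsilon$ and $\mu'(\sigma^{-1}Z)\le\epsilon$. Replace $Q$ by $Q\cap Z$, and put $B=\mathbb N\setminus\bigcup_{l\in Q}A'_l$. Since $\mathbb N\setminus B\subseteq(D_k\setminus D)\cup\sigma^{-1}Z$,
$$\mu(Q)\ge1-3\epsilon,\qquad\mu'(B)\ge1-2\epsilon.$$

Define $(Wf)(l)=1_Q(l)\,u_l(1_Bf)$. This operator factors through $L_2(\nu)$, so it is weakly compact. By the Dunford–Pettis property of $\ell_\infty$, the product $T_\mu W$ is compact. By (12),
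$$\|T_\mu VP_B-T_\mu W\|\le3\epsilon+\mu(\mathbb N\setminus Q)\le6\epsilon.$$
As $\epsilon$ was arbitrary, $T_\mu\in J_{\mu'}$. ∎

Thus no $T_{\mu'}$ lies in the closed ideal generated by the other operators $T_\mu$. Distinct subsets of $\mathcal M$ therefore generate distinct closed ideals, and there are $2^{2^{\mathfrak c}}$ of them. ∎

We do not know whether Theorem C holds without an additional set-theoretic axiom.

## References

[AL] M. Arnott, N. J. Laustsen, *Classifying the closed ideals of bounded operators on two families of non-separable classical Banach spaces*, arXiv:2008.12211.

[B] P. A. H. Brooker, *Asplund operators and the Szlenk index*, arXiv:1003.5710.

[DJT] J. Diestel, H. Jarchow, A. Tonge, *Absolutely Summing Operators*, Cambridge University Press, 1995.

[EOT] J. Ellenberg, R. Oberlin, T. Tao, *The Kakeya set and maximal conjectures for algebraic varieties over finite fields*, Mathematika 56 (2010).

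[FSZ1] D. Freeman, Th. Schlumprecht, A. Zsák, *Closed ideals of operators between the classical sequence spaces*, arXiv:1612.01153.

[FSZ2] D. Freeman, Th. Schlumprecht, A. Zsák, *Banach spaces for which the space of operators has $2^{\mathfrak c}$ closed ideals*, arXiv:2006.15415.

[GMF] I. C. Gohberg, A. S. Markus, I. A. Feldman, *Normally solvable operators and ideals associated with them* (1960), Amer. Math. Soc. Transl. 61 (1967).

[HHH] L. Hambardzumyan, H. Hatami, P. Hatami, *A counter-example to the probabilistic universal graph conjecture via randomized communication complexity*, Discrete Appl. Math. 322 (2022).

[JPS] W. B. Johnson, G. Pisier, G. Schechtman, *Ideals in $L(L_1)$*, arXiv:1811.06571.

[JS] W. B. Johnson, G. Schechtman, *The number of closed ideals in $L(L_p)$*, Acta Math. 227 (2021), 103–113.

[LLR] N. J. Laustsen, R. J. Loy, C. J. Read, *The lattice of closed ideals in the Banach algebra of operators on certain Banach spaces*, J. Funct. Anal. 214 (2004).

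[LOSZ] N. J. Laustsen, E. Odell, Th. Schlumprecht, A. Zsák, *Dichotomy theorems for random matrices and closed ideals of operators on $(\bigoplus\ell_1^n)_{c_0}$*, arXiv:1009.2923.

[LPS] A. Lubotzky, R. Phillips, P. Sarnak, *Ramanujan graphs*, Combinatorica 8 (1988).

[LS] N. J. Laustsen, J. Smith, *Closed ideals of operators on the Baernstein and Schreier spaces*, arXiv preprint, October 2024.

[LSZ] N. J. Laustsen, Th. Schlumprecht, A. Zsák, *The lattice of closed ideals in the Banach algebra of operators on a certain dual Banach space*, J. Operator Theory 56 (2006), 391–402.

[LT] M. Ledoux, M. Talagrand, *Probability in Banach Spaces*, Springer, 1991.

[N] A. B. Nasseri, *Large ideals in $\mathcal B(L^1(0,1))$*, arXiv:2609.18348.

[R1] H. P. Rosenthal, *On the subspaces of $L^p$ ($p>2$) spanned by sequences of independent random variables*, Israel J. Math. 8 (1970).

[R2] H. P. Rosenthal, *The Banach spaces $C(K)$*, in Handbook of the Geometry of Banach Spaces, Vol. 2, North-Holland, 2003.

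[SW] G. Sirotkin, B. Wallis, *Sequence-singular operators*, J. Math. Anal. Appl. 443 (2016).

[SZ] Th. Schlumprecht, A. Zsák, *The algebra of bounded linear operators on $\ell_p\oplus\ell_q$ has infinitely many closed ideals*, arXiv:1409.3480.

[W] B. Wallis, *Closed ideals of operators acting on some families of sequence spaces*, arXiv:1806.00382.
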